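# On homological stability for holomorphic maps from closed Riemann surfaces to varieties of low degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Segal's theorem on spaces of rational functions holds for every smooth projective variety whose dimension is large compared to its degree. For a closed Riemann surface of any genus, the inclusion of the holomorphic maps of degree $e$ into the continuous maps is a homotopy equivalence in a range that grows linearly with $e$. This proves the conjecture of Cohen, Jones and Segal for these targets, which include all smooth hypersurfaces of degree $d$ and dimension at least $4d^2$.

We deduce that the $p$-local homology of these spaces depends, in a range, only on the $p$-adic valuation of $e$. This is the pattern found by Cantero and Palmer for configuration spaces on closed manifolds.

## 1. Introduction

Let $C$ be a closed, connected Riemann surface of genus $\gamma$, and let $X\subset\mathbb P^{n-1}$ be a smooth, connected complex projective variety. The holomorphic maps $C\to X$ of degree $e$ form a subspace of the continuous ones:
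$$\operatorname{Hol}_e(C,X)\longrightarrow \operatorname{Map}_e(C,X).\tag{1.1}$$

This inclusion is the holomorphic counterpart of McDuff's scanning map [McD] from a configuration space to a space of sections. Configuration spaces on a closed manifold have no stabilisation maps. Bendersky–Miller [BM] and Cantero–Palmer [CP] compare them instead by scanning and then localising. In even dimensions and for odd $p$, the outcome is that the stable $p$-local homology of the space of $k$ points depends only on the $p$-adic valuation of $2k-\chi$ [CP, Theorem A].

The spaces $\operatorname{Hol}_e(C,X)$ have no natural stabilisation maps either. For most $X$, however, the analogue of McDuff's theorem is also missing. The model case is the following.

**Theorem ([Se]).** *For $X=\mathbb P^{n-1}$, the map (1.1) is a homology equivalence up to dimension $(e-2\gamma)(2n-3)$.*

Segal asked for which other targets such a statement holds. Following Cohen, Jones and Segal [CJS], who studied based maps from $\mathbb P^1$, it is conjectured for varieties with enough rational curves, in particular for Fano varieties. Theorems of this type are known for:

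- Grassmannians and flag varieties [Ki, BHMM, Hu];
- toric varieties and certain other varieties with a dense orbit of a solvable group [Gu, BHM];
- certain del Pezzo surfaces [DLTT].

All of these targets are rational. For hypersurfaces of low degree, irreducibility and the dimension of spaces of curves are treated in [HRS, BV, HaL].

The closest earlier result is due to Browning and Sawin [BS]. They consider polynomial curves on a smooth affine hypersurface, with a number of variables exponential in the degree. Their geometric circle method gives a spectral sequence, built from configuration spaces of the plane, for the top compactly supported $\ell$-adic cohomology. They leave its degeneration, and the comparison with a double loop space, as conjectures.

**Varieties of low degree.** Suppose that $X$ is a smooth complete intersection of forms $f_1,\dots,f_c$ of degrees $d_1\geq\dots\geq d_c\geq2$. Put
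$$\sigma=d_1+\dots+d_c,\qquad \tau=\prod_{k\geq2}(d_k+2),\qquad \varepsilon=\frac{\dim X+1}{2\tau\sigma}-2\sigma .$$

**Definition 1.1.** We say that $X$ has *low degree* if $\dim X\geq4\tau\sigma^2$, or equivalently if $\varepsilon>0$.

For a hypersurface of degree $d$ the condition is $\dim X\geq 4d^2$.

**Theorem A.** *Let $X$ be a smooth complete intersection of low degree. There is a constant $\kappa$, depending only on $n$, the $d_k$ and $\gamma$, such that (1.1) is $\lfloor\varepsilon e-\kappa\rfloor$-connected for every $e$.*

We call the degrees below $\lfloor\varepsilon e-\kappa\rfloor$ the *stable range*. Neither $X$ nor $C$ is assumed to be general. The theorem includes irrational targets: a very general hypersurface of degree $11$ and dimension $484$ is not even stably rational [Sch].

We also obtain the statement in the form considered in [CJS].

**Theorem B.** *Let $X$ be as in Theorem A, with any base point. For a constant $\kappa$ as above, the inclusion of based maps $\operatorname{Hol}^*_e(\mathbb P^1,X)\to\Omega^2_eX$ is $\lfloor\varepsilon e-\kappa\rfloor$-connected. In the stable range, the integral homology of $\operatorname{Hol}^*_e(\mathbb P^1,X)$ is therefore independent of $e$, and its $i$th homotopy group is $\pi_{i+2}(X)$ for $i\geq1$.*

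The hypothesis that $X$ is a complete intersection can be dropped.

**Corollary C.** *Every smooth, connected projective variety of degree $D\geq2$ and dimension at least $4D^4$ satisfies the conclusions of Theorems A and B.*

We do not expect these bounds to be sharp, and the method does not reach all Fano hypersurfaces.

**Stability for $p$-torsion.** Write $(e)_p$ for the $p$-adic valuation of $e$.

**Corollary D.** *Let $X$ be as in Theorem A and let $p$ be any prime. If $(e)_p=(e')_p$, then in the common stable range*
$$H_*(\operatorname{Hol}_e(C,X);\mathbb Z_{(p)})\cong H_*(\operatorname{Hol}_{e'}(C,X);\mathbb Z_{(p)}).$$
*In particular, rational homological stability holds.*

Remark 5.1 shows that the valuation does affect the $p$-local homotopy type in the stable range.

**Spaces of sections.** Let $X^\circ\subset\mathbb C^n\smallsetminus0$ be the punctured cone over $X$. A line bundle $L$ of degree $e$ on $C$ determines a bundle $X_L^\circ\subset L^{\oplus n}$ with fibre $X^\circ$.

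Let $Y$ and $\Gamma$ be its spaces of holomorphic and of continuous sections. This is the *free case*. In the *based case* we also require sections to take a fixed value $v$ at a fixed point $x_0$. The results above are deduced from the following.

**Theorem E.** *If $X$ has low degree, then in both cases $Y\to\Gamma$ is an isomorphism on integral homology in degrees below $\varepsilon e-\kappa$, for a constant $\kappa$ as above.*

The proof follows the outline of the circle method, as in [BS]. We detect the equations $f_k(g)=0$ by linear functionals $\alpha$. Half-spaces replace additive characters, as in the Fourier–Sato transform [KS], and this allows integer coefficients.

In §2 we show that functionals which are not concentrated on a small divisor contribute nothing in low degrees. The use of critical loci for this purpose comes from Katz [Ka], Pugin and Sawin (see [Sa]). Treating the equations in order of decreasing degree is an idea from [BH]. As far as we recall, Hase-Liu has obtained a quadratic number of variables for the corresponding point count over $\mathbb F_q(t)$, so we claim no novelty for the order of our bound.

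The main new step, in §§3–4, identifies the remaining contribution with the homology of $\Gamma$ through the natural map. We show that both can be recovered from a cover of $C$ by unions of discs, where holomorphic and continuous sections have the same homotopy type. The use of such covers is borrowed from manifold calculus [We].

## 2. Homological vanishing via critical loci

### 2.1. Conventions

Homology has integer coefficients. The symbol $O(1)$ denotes a quantity bounded in terms of $n$, the $d_k$ and $\gamma$. By enlarging $\kappa$ we may assume that $e$ exceeds any such quantity. Put
$$\nu=\frac{n-c}{\tau\sigma},\qquad\text{so that}\qquad \nu-4\sigma=2\varepsilon>0 .$$

Let $D_0$ be the divisor $0$ in the free case and $x_0$ in the based case. For an open set $U\subset C$ containing $D_0$, let $W(U)$ be the affine space of $g\in H^0(U,L)^n$, subject to $g(x_0)=v$ in the based case. Write
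$$W=W(C),\qquad w=\dim_{\mathbb R}W,\qquad V=\bigoplus_kH^0(L^{d_k}(-D_0)).$$
The equations define a polynomial map $f\colon W\to V$. For $\alpha\in V^*$ put $F_\alpha=\alpha\circ f$.

A *zero* of $g$ is a common zero of its $n$ components. For compact $K\subset C$, let $\Omega(K)\subset W$ be the open set of sections with no zero in $K$. Thus $Y=\Omega(C)\cap f^{-1}(0)$.

For a locally compact space $Z$, let $\operatorname{top}Z$ be the supremum of those $i$ with $H^i_c(Z)\neq0$. We use two standard facts.

- If $Z$ has a finite filtration by closed subsets, then $\operatorname{top}Z$ is at most the largest top of a stratum.
- If $Z$ maps to a locally compact space of dimension $\delta$, with fibres of top at most $t$, then $\operatorname{top}Z\leq t+\delta$. This includes the case $t=-\infty$.

Closed half-spaces and half-open intervals have $H_c^*=0$.

### 2.2. The degree of a functional

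Let $M$ be a line bundle on $C$. A functional $\alpha\in H^0(M)^*$ is *carried* by an effective divisor $D$ if it vanishes on $H^0(M(-D))$. Its *degree* is the least degree of such a divisor. For $\alpha=(\alpha_k)\in V^*$ put $\deg\alpha=\sum\deg\alpha_k$.

**Lemma 2.1.** *If $\alpha$ is carried by $D$ and by $D'$, and $\deg D+\deg D'\leq\deg M-2\gamma+1$, then $\alpha$ is carried by $\gcd(D,D')$.*

*Proof.* We have $H^1(M(-\operatorname{lcm}(D,D')))=0$. Hence $H^0(M(-D))+H^0(M(-D'))=H^0(M(-\gcd(D,D')))$. ∎

In the next two lemmas, $L'$ and $A$ are line bundles of degrees $e'$ and $a\geq0$ with
$$2\sigma a\leq e'-2\gamma-1,\tag{2.1}$$
and $P=L'\otimes A^{-1}$.

**Lemma 2.2.** *Let $2\leq d\leq\sigma$, and let $\alpha\in H^0(L'^d)^*$ have degree greater than $(d-1)a$. Then for some $u\in H^0(P)$, the functional $h\mapsto\alpha(u^{d-1}h)$ on $H^0(L'\otimes A^{d-1})$ has degree greater than $(d-1)a$.*

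*Proof.* Suppose not. Put $\rho=(d-1)a$ and $M_i=L'^d\otimes P^{-(d-i)}$, which has degree $ie'+(d-i)a$.

Consider the pairs $(u,D)$ in which $D$ has degree $\rho$ and carries $\alpha(u^{d-1}\cdot)$. They form a variety that maps onto $H^0(P)$. So we can choose $D=D(u)$ holomorphically for $u$ in a non-empty open set $O$. We claim that
$$\alpha\bigl(u^{d-i}\,H^0(M_i(-iD(u)))\bigr)=0\qquad(u\in O,\ 1\leq i\leq d).\tag{2.2}$$

This holds for $i=1$. Assume it for some $i<d$, and take $u'\in H^0(P)$ and $h\in H^0(M_i(-(i+1)D(u)))$. By (2.1) both of these line bundles have degree at least $2\gamma+1$.

Extend $h$ to a holomorphic family $h_t\in H^0(M_i(-iD(u+tu')))$. Locally $h_t=s_t^ik_t$, where $s_t$ is an equation of the divisor and $s_0$ divides $k_0$. So the derivative $\dot h_0$ vanishes on $iD(u)$. Differentiating the identity $\alpha((u+tu')^{d-i}h_t)=0$ now gives
$$(d-i)\,\alpha(u^{d-i-1}u'h)=0.$$
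Multiplication of sections is surjective for two line bundles of degree at least $2\gamma+1$ [Mu, Theorem 6]. Hence the products $u'h$ span $H^0(M_{i+1}(-(i+1)D(u)))$, which proves (2.2).

Let $D_\alpha$ be a divisor of least degree carrying $\alpha$. The case $i=d$ of (2.2) gives $\deg D_\alpha\leq d\rho$. Fix $u\in O$ with no zero on $D_\alpha$, and suppose that $\deg D_\alpha\leq(i+1)\rho$ for some $1\leq i<d$.

The functional $\alpha(u^{d-i}\cdot)$ on $H^0(M_i)$ is carried by $D_\alpha$ and by $iD(u)$. By (2.1) we have $(2i+1)\rho\leq\deg M_i-2\gamma-1$. So Lemma 2.1 shows that it is carried by $G=\gcd(D_\alpha,iD(u))$. Since $u$ is a unit along $D_\alpha$ and $H^0(M_i)\to H^0(M_i|_{D_\alpha})$ is onto,
$$H^0(L'^d(-G))=u^{d-i}H^0(M_i(-G))+H^0(L'^d(-D_\alpha)).$$
Thus $G$ carries $\alpha$, and $\deg D_\alpha\leq i\rho$. Descending to $i=1$ gives $\deg\alpha\leq\rho$, a contradiction. ∎

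**Lemma 2.3.** *Let $I$ be a set of indices with $d_l=d$ for all $l\in I$. Let $\alpha_l\in H^0(L'^d)^*$ for $l\in I$, and suppose that one of them has degree greater than $(d-1)a$. Then the critical locus of the form $\sum_{l\in I}\alpha_l\circ f_l$ on $H^0(L')^n$ has codimension at least $(n-c)(a+1-\gamma)$.*

*Proof.* The locus in $\mathbb C^n$ where $df$ has rank less than $c$ is a closed cone. It meets $f^{-1}(0)$ only at $0$, so its dimension is at most $c$. Choose a linear subspace $N$ of dimension $n-c$ meeting it only at $0$.

Choose $u$ by applying Lemma 2.2 to the distinguished functional $\alpha_{l_0}$. The critical locus is a closed cone, so it suffices to show that it meets the subspace $u\cdot H^0(A)\otimes N$ only at $0$.

Let $0\neq y\in H^0(A)\otimes N$ have divisor of zeros $B$, and write $y=s_By'$. Then $\deg B\leq a$. The differentials $df_l$ at $y'$ give a surjective bundle map
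$$\mathcal O^n\longrightarrow\bigl(A(-B)^{d-1}\bigr)^{\oplus I}.$$
Its kernel $\mathcal K$ has degree at least $-\sigma a$. Subsheaves of $\mathcal O^n$ have non-positive degree, so every quotient line bundle of $\mathcal K$ also has degree at least $-\sigma a$. Serre duality and (2.1) give $H^1(\mathcal K\otimes L')=0$.

Consequently, as $h$ runs through $H^0(L')^n$, the tuple $(df_l(uy)h)_{l\in I}$ runs through all of
$$u^{d-1}H^0\bigl(L'\otimes A^{d-1}(-(d-1)B)\bigr)^{\oplus I}.$$
If $uy$ were critical, then $(d-1)B$ would carry $\alpha_{l_0}(u^{d-1}\cdot)$. This contradicts the choice of $u$. ∎

**Lemma 2.4.** *Let $0\leq j\leq e/2$, let $\alpha\in V^*$ have degree greater than $j$, and let $B$ be an effective divisor of degree $b$. There is a subspace $\Lambda\subset H^0(L(-D_0-B))^n$ with*
$$\dim_{\mathbb C}\Lambda\geq\nu j-(n-c)b-O(1)$$
*and the following property. Unless $\Lambda=0$, the restriction of $F_\alpha$ to each coset of $\Lambda$ in $W$ has degree at least $2$, and its leading form has no critical point other than $0$.*

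*Proof.* Let $D_k$ be a divisor of least degree $j_k$ carrying $\alpha_k$, and put $s_k=j_1+\dots+j_{k-1}$. Let $k$ be the first index with
$$j_k-d_ks_k>j/\tau.$$
As long as this inequality fails, induction gives $s_{l+1}\leq(j/\tau)\prod_{2\leq i\leq l}(d_i+2)$. Since $s_{c+1}>j$, such a $k$ exists.

We have $e-s_k\geq2j/\tau$. This is clear for $k=1$. For $k\geq 2$ it holds because $s_k\leq j/4$ and $\tau\geq4$.

Put $L'=L(-D_0-B-D_1-\dots-D_{k-1})$. On each coset of $H^0(L')^n$ the functions $\alpha_l\circ f_l$ with $l<k$ are constant. So $F_\alpha$ has degree at most $d_k$ there. Its part of degree $d_k$ is the form $\sum\alpha_l\circ f_l$ on $H^0(L')^n$, summed over those $l\geq k$ with $d_l=d_k$.

The restriction of $\alpha_k$ to $H^0(L'^{d_k})$ has degree at least
$$j_k-d_k(1+b+s_k)>j/\tau-d_k(b+1).$$
Set $a=\lfloor j/(\tau\sigma)\rfloor-b-\gamma-1$. If $a<0$, take $\Lambda=0$. Otherwise the inequalities above give (2.1) and the hypothesis of Lemma 2.3.

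The critical locus of the leading form therefore has codimension $\lambda\geq(n-c)(a+1-\gamma)$. By Bertini's theorem, a general subspace $\Lambda\subset H^0(L')^n$ of dimension $\lambda$ has the required property. ∎

### 2.3. Removing sections with zeros

The next lemma is a form of the filtration by common zeros used in [Se]. Let $W'$ be a finite-dimensional real affine space of holomorphic sections of $L^{\oplus n}$ near a compact set $K$. Write $W'(-B)$ for the sections in $W'$ that vanish on a divisor $B$.

**Lemma 2.5.** *Let $\Theta\subset W'$ be locally closed and let $q\geq1$. Suppose that, for effective divisors $B$ supported in $K$,*

1. *$\operatorname{top}(\Theta\cap W'(-B))\leq t-3\deg B$ if $\deg B<q$;*
2. *$\dim_{\mathbb R}W'(-B)\leq t-3q$ if $\deg B=q$.*

*Then the set of $g\in\Theta$ with no zero in $K$ has top at most $t$.*

*Proof.* Let $\Theta_B$ consist of the $g\in\Theta$ whose divisor of zeros in $K$ is exactly $B$. We prove that $\operatorname{top}\Theta_B\leq t-3b$ by descending induction on $b=\deg B<q$.

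Having at least $b'$ zeros in $K$, counted with multiplicity, is a closed condition. Use it to filter the complement of $\Theta_B$ in $\Theta\cap W'(-B)$.

For $b<b'<q$, the stratum with exactly $b'$ zeros maps continuously to $\operatorname{Sym}^{b'-b}K$, with fibres of the form $\Theta_{B'}$. Its top is at most $t-3b'+2(b'-b)$. The last stratum, with at least $q$ zeros, has dimension at most $t-3q+2(q-b)$.

All these numbers are at most $t-3b-1$. The long exact sequence for $H_c^*$ and condition 1 complete the induction. ∎

**Proposition 2.6.** *Let $0\leq j\leq e/2$ and let $\alpha\in V^*$ have degree greater than $j$.*

1. *The critical locus of $F_\alpha$ has complex codimension at least $\nu j-O(1)$ in $W$.*
2. *For every compact $K\subset C$ and every $i<\nu j-O(1)$,*
$$H_i\bigl(\Omega(K),\ \Omega(K)\cap\{\operatorname{Re}F_\alpha<0\}\bigr)=0.$$

*Proof.* Let $F$ be a polynomial on $\mathbb C^\lambda$ whose leading form is as in Lemma 2.4. Its gradient tends to infinity at infinity, so it has finitely many critical points. Part 1 follows from Lemma 2.4 with $B=0$.

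Such an $F$ is tame in the sense of [Br]. Morse theory for $\operatorname{Re}F$ shows that $\mathbb C^\lambda$ is obtained from $\{\operatorname{Re}F<0\}$, up to homotopy, by attaching $\lambda$-cells. By duality, $\operatorname{top}\{\operatorname{Re}F\geq0\}\leq\lambda$.

Put $\Theta=\{\operatorname{Re}F_\alpha\geq0\}\subset W$ and $q=e-2\gamma$. For $b=\deg B\leq q$, the space $W(-B)$ is empty or has real dimension $w-2nb$. Projecting along the subspace $\Lambda$ of Lemma 2.4 gives
$$\operatorname{top}(\Theta\cap W(-B))\leq w-2nb-\dim_{\mathbb C}\Lambda\leq w-\nu j-3b+O(1).$$
We also have $w-2nq\leq w-\nu j-3q+O(1)$, since $\nu j\leq ne/2$. So Lemma 2.5 applies with $t=w-\nu j+O(1)$. Poincaré–Lefschetz duality gives part 2. ∎

## 3. Zero sets via half-spaces

Write $\operatorname{Ch}$ for singular chains. A complex is *$k$-connective* if its homology vanishes in degrees below $k$. A map is a *$k$-equivalence* if its homotopy fibre is $k$-connective.

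### 3.1. The transform

Let $\mathcal A$ be a closed subset of a finite-dimensional vector space. Let $Z$ be a space and $\mathcal N\subset Z\times\mathcal A$ an open subset, with slices $\mathcal N_\alpha\subset Z$. Sheafify the presheaf
$$O\longmapsto\operatorname{Ch}\bigl(Z,\{z:\{z\}\times O\subset\mathcal N\}\bigr)$$
on $\mathcal A$. Since simplices are compact, the stalk at $\alpha$ is $\operatorname{Ch}(Z,\mathcal N_\alpha)$.

**Definition 3.1.** Let $\Phi(Z,\mathcal A)$ be the result of applying $R\Gamma_c(\mathcal A,-)$ to this complex of sheaves, graded homologically.

This is covariant for maps of $Z$ that preserve the sets $\mathcal N_\alpha$. It has restriction maps to closed subsets of $\mathcal A$. Since $\mathcal A$ has finite cohomological dimension, it has the following properties.

**(a)** If a complex of sheaves on a locally closed set of dimension $\delta$ has $k$-connective stalks, its $R\Gamma_c$ is $(k-\delta)$-connective. Also, $R\Gamma_c$ commutes with sequential colimits.

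**(b)** Suppose that $0\in\mathcal A$, that $\mathcal N_0=\varnothing$, and that $\mathcal N_\alpha\to Z$ is a weak equivalence for $\alpha\neq0$. Then restriction to $0$ is an equivalence $\Phi(Z,\mathcal A)\to\operatorname{Ch}(Z)$.

**(c)** If $Z$ is open in $\mathbb R^w$, then
$$H_i\Phi(Z,\mathcal A)\cong H_c^{w-i}\bigl((Z\times\mathcal A)\smallsetminus\mathcal N\bigr),$$
naturally for open inclusions.

To see (c), recall that chains on an open subset of $\mathbb R^w$ compute its compactly supported cohomology, shifted by $w$ and naturally in the subset. This gives a map from our complex to the shifted direct image with proper supports of the constant sheaf on $(Z\times\mathcal A)\smallsetminus\mathcal N$. It is an equivalence on stalks by proper base change.

### 3.2. Thickening a zero set

Let $\Omega$ be open in an affine space modelled on a complex Fréchet space $E$, and let $f$ be a polynomial map on it. Suppose that the points of $\mathcal A\ni0$ act as linear functionals on the target of $f$, and that this pairing is continuous. We always equip $\Omega$ with the sets $\mathcal N_\alpha=\{\operatorname{Re}\alpha f<0\}$.

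Let $Y'\subset\Omega\cap f^{-1}(0)$ be a subspace such that $\alpha\circ df_g\neq0$ for all $g\in Y'$ and all $\alpha\in\mathcal A\smallsetminus0$. Its *thickening* is
$$Z=\{(g,h)\in Y'\times E: g+th\in\Omega\text{ for }0\leq t\leq1\},$$
equipped with the sets
$$\mathcal N_\alpha=\Bigl\{(g,h)\in Z:\tfrac{d}{dt}\operatorname{Re}\alpha f(g+th)<0\text{ for }0\leq t\leq1\Bigr\}.$$
The map $Z\to\Omega$ given by $(g,h)\mapsto g+h$ preserves the sets $\mathcal N_\alpha$. Restricting to $\alpha=0$ and forgetting $h$ gives a second map. We obtain
$$\operatorname{Ch}(Y')\longleftarrow\Phi(Z,\mathcal A)\longrightarrow\Phi(\Omega,\mathcal A).\tag{3.1}$$

**Lemma 3.2.** *The left-hand map in (3.1) is an equivalence.*

*Proof.* Shrinking $h$ retracts $Z$ onto $Y'$. For $\alpha\neq0$, put
$$\mathcal N'_\alpha=\{(g,h)\in Y'\times E:\operatorname{Re}\alpha(df_gh)<0\}.$$
This set is open and has non-empty convex fibres over $Y'$. By a partition of unity, its projection to $Y'$ is a homotopy equivalence.

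Multiplying $h$ by $t\in(0,1]$ preserves $\mathcal N_\alpha\subset\mathcal N'_\alpha$. For small $t$ it carries any given compact subset of $\mathcal N'_\alpha$ into $\mathcal N_\alpha$. Hence $\mathcal N_\alpha\to Y'$ is a weak equivalence, and (b) applies. ∎

**Lemma 3.3.** *Suppose that $E$ and the target $V$ of $f$ are finite-dimensional, and that $\mathcal A=V^*$. Put $Y=\Omega\cap f^{-1}(0)$ and $y=\dim_{\mathbb C}E-\dim_{\mathbb C}V$. Let $Y'\subset Y$ be the locus where $df$ is onto. Then on $H_i$ the right-hand map in (3.1) is isomorphic to*
$$H_c^{2y-i}(Y')\longrightarrow H_c^{2y-i}(Y).$$

*Proof.* Consider the set $\{(g,\alpha):\operatorname{Re}\alpha f(g)\geq0\}$. Its fibre over $g\in\Omega$ is $V^*$ if $g\in Y$, and a closed half-space otherwise. So (c) gives $H_i\Phi(\Omega,V^*)\cong H_c^{2y-i}(Y)$, naturally for open subsets of $\Omega$.

Choose a tubular neighbourhood
$$\Omega'\cong\{(g,x)\in Y'\times V:|x|<\delta(g)\}$$
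of $Y'$ on which $f$ is the projection to $x$. By (b), $\Phi(\Omega',V^*)\simeq\operatorname{Ch}(\Omega')$.

Let $Z'$ be the thickening of $Y'$ in $\Omega'$. By Lemma 3.2, the maps from $\Phi(Z',V^*)$ to $\Phi(Z,V^*)$ and to $\Phi(\Omega',V^*)$ are both equivalences. The claim follows from naturality for $\Omega'\subset\Omega$. ∎

## 4. Homological stability via covers by discs

We use the following theorem of Hamm and Lê [Ha, HL].

**Fact 4.1.** *Let $Q$ be a complex algebraic local complete intersection of pure dimension, and let $Q'$ be a closed subvariety of codimension at least $k$. Then the pair $(Q,Q\smallsetminus Q')$ is $(k-1)$-connected.*

For example, $X^\circ$ is $(n-c-2)$-connected.

We also use a standard approximation result [Pa]. If an increasing sequence of finite-dimensional affine subspaces has dense union in a Fréchet space, then the homology of any open set is the colimit of the homologies of its intersections with these subspaces.

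### 4.1. Three cubes

Put
$$m=\lfloor e/2\rfloor-\gamma-1,\qquad r=4m+1.$$
Then $(\nu-4\sigma)m=\varepsilon e-O(1)$. Sections of $L(-D_0)$ realise all jets along any divisor of degree at most $2m$.

Let $\mathfrak M\subset V^*$ be the set of functionals of degree at most $m$. It is a finite union of proper images of vector bundles over products of symmetric powers of $C$. Hence it is closed and has real dimension at most $4m$.

By Lemma 2.1, each component $\alpha_k$ of $\alpha\in\mathfrak M$ is carried by a unique divisor of least degree. The *support* of $\alpha$ is the union of the supports of these divisors. For compact $K$, let $\mathfrak M(K)$ be the closed subset of functionals supported in $K$.

Each $\alpha_k$ factors through jets along its divisor. So $\mathfrak M(K)$ pairs with holomorphic sections defined only on a neighbourhood of $K$. This pairing is continuous, as one sees on the vector bundles just mentioned.

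Give $C$ a conformal metric of constant curvature. Choose $r$ fine geodesic triangulations in general position. Then no point lies on three of the $1$-skeleta, and $x_0$ lies on none. Let $U_i$ be the union of the open triangles of the $i$th triangulation. Let $K_i$ be a union of slightly smaller closed geodesic triangles, one in each open triangle.

For $T\subset\{1,\dots,r\}$ put
$$U_T=\bigcap_{i\in T}U_i,\qquad K_T=\bigcap_{i\in T}K_i,\qquad U_\varnothing=K_\varnothing=C.$$
If the smaller triangles are large enough, the following hold.

- Every point lies in all but at most two of the $K_i$. Hence any $2m$ points lie in a common $K_i$.
- For $T\neq\varnothing$, each component of $U_T$ is convex and meets $K_T$ in a convex set with non-empty interior.
- The point $x_0$ is interior to every $K_i$.

For $T\neq\varnothing$, choose a set $S$ of *centres*, one in the interior of each component of $K_T$. In the based case we take $x_0$ as one of them. On each component of $U_T$, trivialise $L$. Also choose a holomorphic coordinate $z$ that vanishes at the centre and makes the geodesics through the centre straight. The components of $U_T$ and $K_T$ are then star-shaped.

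Let $\Omega_T\subset W(U_T)$ be the open set of sections with no zero in $K_T$. For $T\neq\varnothing$, let $Y_T\subset\Omega_T$ consist of the sections with values in $X_L^\circ$ on all of $U_T$. Let $Y_\varnothing=Y^{\rm sm}$ be the locus in $Y$ where $f\colon W\to V$ is a submersion.

For $T\neq\varnothing$ and $g\in Y_T$, the differential $df_g$ is a surjective bundle map on a union of discs. It is therefore surjective on sections. So every $Y_T$ has a thickening $Z_T$ in $\Omega_T$.

Let $\Gamma(K)$ denote the space of continuous sections of $X_L^\circ$ over $K$, with value $v$ at $x_0$ in the based case. Restriction makes
$$\mathsf Q_T=\operatorname{Ch}(\Gamma(K_T)),\qquad\mathsf P_T=\Phi(Z_T,\mathfrak M(K_T)),\qquad\mathsf R_T=\Phi(\Omega_T,\mathfrak M(K_T))$$
into $r$-cubes, and (3.1) gives maps of cubes
$$\mathsf Q\longleftarrow\mathsf P\longrightarrow\mathsf R.$$

The *total fibre* of a cube is the homotopy fibre of the map from its initial entry to the homotopy limit of the others. It has a finite filtration whose quotients are the entries, with the entry at $T$ shifted down by $|T|$.

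**Lemma 4.2.** *The map $\mathsf P_\varnothing\to\mathsf Q_\varnothing$ is equivalent to $\operatorname{Ch}(Y^{\rm sm})\to\operatorname{Ch}(\Gamma)$. For $T\neq\varnothing$, the map $\mathsf P_T\to\mathsf Q_T$ is an equivalence.*

*Proof.* Apply Lemma 3.2. For $T\neq\varnothing$, the homotopy $g(z)\mapsto g(tz)$ retracts both $Y_T$ and $\Gamma(K_T)$ onto $(X^\circ)^{S\smallsetminus D_0}$. ∎

### 4.2. The initial entry

**Lemma 4.3.** *The variety $Y$ is a local complete intersection of pure dimension $y=\dim_{\mathbb C}W-\dim_{\mathbb C}V$, and $Y\smallsetminus Y^{\rm sm}$ has codimension at least $\varepsilon e-O(1)$. The map $\mathsf P_\varnothing\to\mathsf R_\varnothing$ is an $(\varepsilon e-O(1))$-equivalence.*

*Proof.* Note that $\dim_{\mathbb C}V=2\sigma m+O(1)$.

A point $g\in Y\smallsetminus Y^{\rm sm}$ is critical for some $F_\alpha$ with $\alpha\neq0$. We cannot have $\alpha\in\mathfrak M$, because $df_g$ is a surjective bundle map and all jets along the divisors of $\alpha$ are realised. Proposition 2.6(1) with $j=m$ therefore gives
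$$\dim(Y\smallsetminus Y^{\rm sm})\leq\dim V+\dim W-\nu m+O(1)=y-(\nu-4\sigma)m+O(1).$$
Every component of $Y$ has dimension at least $y$, so the first assertion follows.

By Lemma 3.2, the map $\mathsf P_\varnothing\to\mathsf R_\varnothing$ is equivalent to the composite
$$\Phi(Z_\varnothing,V^*)\longrightarrow\Phi(\Omega(C),V^*)\longrightarrow\Phi(\Omega(C),\mathfrak M).$$
The first map is an $(\varepsilon e-O(1))$-equivalence by Lemma 3.3 and the codimension estimate.

Over $V^*\smallsetminus\mathfrak M$ the stalks are $(\nu m-O(1))$-connective, by Proposition 2.6(2). This set has real dimension at most $4\sigma m+O(1)$. By (a), the second map is also an $(\varepsilon e-O(1))$-equivalence. ∎

### 4.3. Unions of discs

**Lemma 4.4.** *For $T\neq\varnothing$, the map $\mathsf P_T\to\mathsf R_T$ is a $((\nu-2)m-O(1))$-equivalence.*

*Proof.* Write $K=K_T$. Let $J$ be the space of jets along $mS+D_0$ of sections in $W(U_T)$ that have no zero in $S$. The equations induce a map
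$$J\longrightarrow V_S=\bigoplus_kH^0\bigl(L^{d_k}(-D_0)|_{mS}\bigr),$$
which is a submersion along its zero set $Y_S$. Let $Z_S$ be the thickening of $Y_S$.

The set $\mathfrak M(S)$ is the closed subset of $V_S^*$ consisting of functionals of degree at most $m$. Taking jets gives a commutative diagram
$$\begin{array}{ccccc}
\mathsf P_T&\longrightarrow&\Phi(Z_S,\mathfrak M(S))&\longleftarrow&\Phi(Z_S,V_S^*)\\
\downarrow&&\downarrow&&\downarrow\\
\mathsf R_T&\overset{\phi}\longrightarrow&\Phi(J,\mathfrak M(S))&\overset{\psi}\longleftarrow&\Phi(J,V_S^*).
\end{array}$$
Both $Y_T$ and $Y_S$ retract onto the constant sections, so the top maps are equivalences by Lemma 3.2. The right vertical map is an equivalence by Lemma 3.3. It remains to treat $\psi$ and $\phi$.

*The map $\psi$.* Twist $L$ by a very large multiple of a point outside $U_T$. This changes neither $J$ nor $V_S$. After the twist, $\Omega(S)\to J$ is a bundle of affine spaces and $V\to V_S$ is onto. By Lemma 2.1, the degree of $\alpha\in V_S^*$ as an element of $V^*$ is computed by divisors contained in $mS$.

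The constants in Proposition 2.6 do not depend on the line bundle. So the stalk at a functional of degree $j$ is $(\nu j-O(1))$-connective. The functionals of degree $j$ in $V_S^*$ lie in finitely many subspaces of real dimension $2j$. Filtering by degree and using (a), we find that $\psi$ is a $((\nu-2)m-O(1))$-equivalence.

*The map $\phi$.* We show that it is an equivalence. For $N>m$, let $W^N\subset W(U_T)$ consist of the sections that are polynomials in $z$ of degree at most $N$ on each component. By Runge's theorem their union is dense. By approximation and (a), we may replace $W(U_T)$ with $W^N$.

Let $\Omega^N(K)$ and $\Omega^N(S)$ consist of the sections in $W^N$ with no zero in $K$ and in $S$ respectively. Then $\phi$ is the composite
$$\Phi(\Omega^N(K),\mathfrak M(K))\to\Phi(\Omega^N(K),\mathfrak M(S))\to\Phi(\Omega^N(S),\mathfrak M(S))\to\Phi(J,\mathfrak M(S)).$$
The last map is an equivalence, because $\Omega^N(S)\to J$ is a bundle of affine spaces.

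For the other two, regard $K$ as a subset of a disjoint union of coordinate planes. It is the unit ball of a continuous, positively homogeneous function $\|z\|$ that vanishes only on $S$. Let $o(\alpha)$ be the maximum of $\|z\|$ on the support of $\alpha$, with $o(0)=0$. For $g\in\Omega^N(S)$, let $i(g)\in(0,\infty]$ be the minimum of $\|z\|$ on the zeros of $g$.

The dilations $z\mapsto tz$ act on polynomials and on finitely supported functionals. They preserve $\alpha f(g)$ and the degrees of the $\alpha_k$, and they multiply $o$ and $i$ by $t$.

By (c), it suffices to show that the following two sets have $H^*_c=0$:
$$\mathcal X_1=\{(g,\alpha):\operatorname{Re}\alpha f(g)\geq0,\ \ 0<o(\alpha)\leq1<i(g)\},$$
$$\mathcal X_2=\{(g,\alpha):\operatorname{Re}\alpha f(g)\geq0,\ \ o(\alpha)=0,\ \ i(g)\leq1\}.$$
Here $g\in\Omega^N(S)$ and $\alpha\in\mathfrak M(K)$.

Stratify $\mathcal X_1$ by the degrees of the $\alpha_k$. On each stratum $o$ is continuous, and dilation by $1/o$ maps the stratum to its subset $\{o=1\}$. The fibre over $(g,\alpha)$ is the half-open interval $(1/i(g),1]$. Hence $H_c^*(\mathcal X_1)=0$.

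Stratify $\mathcal X_2$ by recording, on each plane, the largest degree of the $n$ polynomials and the degree of their greatest common divisor. On each stratum $i$ is continuous. Dilation by $1/i$ maps the stratum to its subset $\{i=1\}$, with fibres $(0,1]$. Hence $H^*_c(\mathcal X_2)=0$. ∎

### 4.4. Descent

**Lemma 4.5.** *The total fibre of $\mathsf R$ is $((2n-11)m-O(1))$-connective.*

*Proof.* We first treat the cube $\mathsf R'_T=\Phi(\Omega(K_T),\mathfrak M(K_T))$, which uses only global sections.

Fix $\alpha\in\mathfrak M$. Let $\Theta_T=\Omega(K_T)\cap\{\operatorname{Re}F_\alpha\geq0\}$ if $\alpha$ is supported in $K_T$, and $\Theta_T=\varnothing$ otherwise. By duality, the cube of stalks at $\alpha$ is obtained from the cube of sheaves $\mathbb Z_{\Theta_T}$ on $W$ by applying $R\Gamma_c$ and shifting by $w$. The total complex of this cube of sheaves lies in cohomological degrees $0,\dots,r$.

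Suppose that $g$ has fewer than $m$ zeros. Then its zeros and the support of $\alpha$ lie in a common $K_i$. So $g\in\Theta_T$ if and only if $g\in\Theta_{T\cup\{i\}}$, and the total complex is acyclic at $g$.

The remaining $g$ form a closed set of real dimension at most $w-2(n-1)m$. Hence the total fibre of the cube of stalks is $(2(n-1)m-r)$-connective. By (a), the total fibre of $\mathsf R'$ is $((2n-10)m-1)$-connective.

We now compare $\mathsf R'_T$ with $\mathsf R_T$. They agree for $T=\varnothing$. For $T\neq\varnothing$, choose an increasing sequence of real affine subspaces of $W(U_T)$ with dense union. Let it start with $W$, and let each term be a hyperplane in the next. Let $W'\subset W''$ be consecutive terms, with $W'=\{\ell=0\}$.

Fix $\alpha\in\mathfrak M(K_T)$ and let $D$ be the sum of its divisors, so that $\deg D\leq m$. Let $G$ be an open set of jets along $D_0+D$, and put
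$$\Theta^\pm=\{g\in W'':g|_{D_0+D}\in G,\ \pm\ell(g)\geq0\}.$$

Suppose that $\deg B<m$. The subspace $W'$ already realises all admissible jets along $D_0+D+B$. So $\ell$ is non-constant on the fibres of the map from $W''$ to these jets. The non-empty fibres of $\Theta^\pm\cap W''(-B)$ over these jets are therefore closed half-spaces, and this set has $H_c^*=0$.

Lemma 2.5 now applies with $q=m$ and $t=\dim_{\mathbb R}W''-(2n-3)m$. The sets $\Theta^\pm\cap\Omega_T$ are manifolds with a common boundary, namely their intersection with $W'$. By Lefschetz duality, their homology relative to this boundary vanishes below degree $(2n-3)m$. Thus the manifold
$$\{g\in W''\cap\Omega_T:g|_{D_0+D}\in G\}$$
has no homology relative to its intersection with $W'$ below that degree.

Apply this with $G$ the set of all jets, and with $G=\{\operatorname{Re}\alpha f<0\}$, and pass to the colimit. We find that $\mathsf R'_T\to\mathsf R_T$ is a $((2n-3)m-O(1))$-equivalence on stalks. We lose at most $4m$ degrees by (a), and at most $r$ more on taking total fibres. ∎

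### 4.5. Proof of Theorem E

By Lemmas 4.3 and 4.4, the map from the total fibre of $\mathsf P$ to that of $\mathsf R$ is a $k$-equivalence with
$$k=\min\{(\nu-4\sigma)m,\ (\nu-2)m-r\}-O(1)=\varepsilon e-O(1).$$
Here we used $4\sigma\geq8$.

We have $\nu\leq(n-c)/2$ and $n-c\geq17$. So by Lemma 4.5 the total fibre of $\mathsf R$ is $(\nu m-O(1))$-connective. By Proposition A.1 the same holds for $\mathsf Q$. Therefore the total fibres of $\mathsf P$ and $\mathsf Q$ are both $(\varepsilon e-O(1))$-connective.

By Lemma 4.2, the fibre of the map between them is the fibre of $\operatorname{Ch}(Y^{\rm sm})\to\operatorname{Ch}(\Gamma)$. This proves the theorem for $Y^{\rm sm}$. Lemma 4.3 and Fact 4.1 give it for $Y$. ∎

## 5. From sections to maps

### 5.1. Proof of Theorems A and B

Consider either the free case, or the based case with $C=\mathbb P^1$ and $x_0=0$. We first show that $Y^{\rm sm}$ is simply connected.

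The variety $\overline Y=f^{-1}(0)\subset W$ is contractible. In the free case it is a cone. In the based case it contracts by $g(z)\mapsto g(tz)$.

A non-zero section in $\overline Y$ with divisor of zeros $B$ is a point of the space $Y$ for the line bundle $L(-B)$. Let $b=\deg B$. If $e-b$ exceeds a fixed constant, Lemma 4.3 shows that the sections with $b$ zeros form a set of dimension at most $y-(n-\sigma-1)b$. For the remaining values of $b$ the dimension is at most $e+O(1)$, whereas $y=(n-\sigma)e+O(1)$.

Thus $\overline Y$ is a complete intersection, and $\overline Y\smallsetminus Y^{\rm sm}$ has codimension at least $3$. By Fact 4.1, $Y^{\rm sm}$ is simply connected.

The space $\Gamma$ is simply connected because $X^\circ$ is $3$-connected. By §4.5 and Whitehead's theorem, $Y^{\rm sm}\to\Gamma$ is $(\varepsilon e-O(1))$-connected. By Fact 4.1, so is $Y\to\Gamma$.

*Proof of Theorem B.* In the based case, $Y=\operatorname{Hol}_e^*(\mathbb P^1,X)$. The projection $\Gamma\to\Omega_e^2X$ is a principal bundle with contractible group $\operatorname{Map}_*(S^2,\mathbb C^*)$. ∎

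*Proof of Theorem A.* Choose a Poincaré bundle on $\operatorname{Pic}^e(C)\times C$. As $L$ varies, the spaces $Y^{\rm sm}\subset Y\subset\Gamma$ form families $\mathbf Y^{\rm sm}\subset\mathbf Y\subset\mathbf\Gamma$ over $\operatorname{Pic}^e(C)$. The first is a submersion and the last is a fibre bundle.

Replace $\mathbf Y^{\rm sm}\to\mathbf\Gamma$ by its fibrewise mapping path space. The resulting map to $\mathbf\Gamma$ is a Serre microfibration. Indeed, a homotopy in $\mathbf\Gamma$ projects to $\operatorname{Pic}^e(C)$ and lifts to $\mathbf Y^{\rm sm}$ for a short time. The paths then extend because $\mathbf\Gamma\to\operatorname{Pic}^e(C)$ is a fibration.

The fibres of this microfibration are the homotopy fibres of the maps $Y^{\rm sm}\to\Gamma$. A Serre microfibration with $k$-connected fibres is $(k+1)$-connected [GRW, Proposition 2.6]. So $\mathbf Y^{\rm sm}\to\mathbf\Gamma$ is $(\varepsilon e-O(1))$-connected. By Lemma 4.3 and Fact 4.1, the same holds for $\mathbf Y\to\mathbf\Gamma$.

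Now divide by the free action of $\mathbb C^*$. We have $\mathbf Y/\mathbb C^*=\operatorname{Hol}_e(C,X)$, so it remains to show that the fibre bundle $\mathbf\Gamma/\mathbb C^*\to\operatorname{Map}_e(C,X)$ is a weak equivalence.

Its fibre over $\varphi$ consists of a point $L\in\operatorname{Pic}^e(C)$ and a topological isomorphism $L\cong\varphi^*\mathcal O(1)$, up to scalars. This is a principal bundle over $\operatorname{Pic}^e(C)$ with group $\operatorname{Map}(C,\mathbb C^*)/\mathbb C^*\simeq H^1(C;\mathbb Z)$. Its monodromy is the standard isomorphism $\pi_1\operatorname{Pic}^e(C)\cong H^1(C;\mathbb Z)$. Hence the fibre is weakly contractible. ∎

### 5.2. Proof of Corollary C

Replace the ambient projective space by the linear span of $X$. The codimension $c$ is then at most $D-1$. A smooth subvariety of $\mathbb P^N$ of degree $D$ and codimension $c$ is a complete intersection if $D\leq N/(2c)$ [BEL, Corollary 3]. So $X$ is a complete intersection, with all $d_k\geq2$ and $\prod d_k=D$.

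Since $d_k+2\leq d_k^2$, we have $\tau\sigma^2\leq(D/d_1)^2(cd_1)^2\leq D^4$. Hence $X$ has low degree. ∎

### 5.3. Proof of Corollary D

As in [BM, CP], we compare components using self-equivalences that exist after working at one prime. Here they come from Sullivan's Galois symmetries.

Smooth complete intersections of the same dimension and multidegree are diffeomorphic. So in studying $\operatorname{Map}(C,X)$ we may assume that $X$ is defined over $\mathbb Q$. Then $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ acts by homotopy equivalences on the $p$-completion $X_p^\wedge$ [Su].

The group $H^2(X)$ is generated by the hyperplane class. Hence the action on $\pi_2(X^\wedge_p)=\mathbb Z_p$ is by the cyclotomic character or its inverse, and every unit of $\mathbb Z_p$ occurs.

If $(e)_p=(e')_p$, postcomposition therefore gives an equivalence
$$\operatorname{Map}_e(C,X_p^\wedge)\simeq\operatorname{Map}_{e'}(C,X_p^\wedge).$$
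These spaces are the $p$-completions of $\operatorname{Map}_e(C,X)$ and $\operatorname{Map}_{e'}(C,X)$, which are nilpotent and of finite type [BK, Chapters V and VI]. So the latter have isomorphic $\mathbb Z_{(p)}$-homology, and Theorem A gives the first claim. For rational stability, choose a prime dividing neither $e$ nor $e'$. ∎

**Remark 5.1.** Let $N=\dim X$ and let $\iota$ generate $\pi_2(X)$. We have $\pi_{N-1}(X)=0$. The boundary map of the evaluation fibration is a Whitehead product [Wh], so for large $e$ Theorem A gives
$$\pi_{N-1}\operatorname{Hol}_e(\mathbb P^1,X)\cong\pi_{N+1}(X)\big/\,e\cdot[\iota,\pi_N(X)].$$
Suppose that $X$ has a non-zero primitive rational class in degree $N$. Its product with the hyperplane class vanishes, and this relation makes $[\iota,-]$ rationally non-zero on $\pi_N(X)$. The order of the $p$-torsion of the group above then increases strictly with $(e)_p$. This parallels the calculation for even-dimensional spheres in [CP].

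## Appendix A. Descent for spaces of continuous sections

The following statement is of a kind familiar from manifold calculus. We include a proof for the covers of §4.1.

**Proposition A.1.** *The total fibre of the cube $T\mapsto\operatorname{Ch}(\Gamma(K_T))$ is $\frac r2(n-c-3)$-connective.*

*Proof.* Triangulate $C$ so that the $K_i$ are subcomplexes and $x_0$ is a vertex. Consider the finite poset of subcomplexes containing $D_0$, and put $F(B)=\operatorname{Ch}(\Gamma(B))$. For a downward closed subset $\mathcal I$ of this poset, let $F(\mathcal I)$ be the homotopy limit of $F$ over $\mathcal I$.

The whole poset gives $F(C)$. By cofinality, the set $\mathcal I_0$ of subcomplexes contained in some $K_i$ gives $\operatorname{holim}_{T\neq\varnothing}F(K_T)$.

Add the remaining subcomplexes $B$ to $\mathcal I_0$ one at a time, in order of size. At each step the fibre of $F(\mathcal I\cup\{B\})\to F(\mathcal I)$ is the fibre of
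$$F(B)\longrightarrow\operatorname*{holim}_{B'\subsetneq B}F(B').$$
Let $B$ have $q$ maximal simplices outside $D_0$. By cofinality again, this fibre is the total fibre of the $q$-cube obtained by deleting the interiors of subsets of these simplices.

All section spaces in that cube fibre over the one in which all $q$ interiors are deleted. Their fibres are products of spaces of the form $\Omega^iX^\circ$ with $i\leq2$, one for each simplex retained. The reduced chains of each factor are $(n-c-3)$-connective.

On fibres, the total fibre of the cube is the tensor product of these $q$ reduced complexes. By the Serre spectral sequence, the total fibre of the cube itself is $q(n-c-3)$-connective.

Finally, each simplex lies in all but at most two of the $K_i$, whereas $B$ lies in none. Hence $q\geq r/2$. ∎
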